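# Infinitely many monotone self-similar blowup profiles for NLS and CGL, without a computer

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every dimension and every mass-supercritical power up to the energy-critical one, we prove that the focusing nonlinear Schrödinger equation has infinitely many radial self-similar singular solutions with strictly decreasing modulus. Infinitely many of them continue to branches of such solutions of the complex Ginzburg–Landau equation. The proof uses no numerical input. It gives, in stronger form, the existence statements that Dahne and Figueras proved by computer. It does not give their non-monotone profiles or their numerical enclosures.

## 1. Introduction

Consider
$$i\partial_t\Psi+(1-i\epsilon)\Delta\Psi+|\Psi|^{2\sigma}\Psi=0\quad\text{on }\mathbb R^d,\qquad s:=\frac d2-\frac1\sigma. \tag{1}$$
This is the nonlinear Schrödinger equation (NLS) for $\epsilon=0$ and the complex Ginzburg–Landau equation (CGL) for $\epsilon>0$. Zakharov's ansatz
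$$\Psi=(2\kappa(T-t))^{-\frac12(\frac1\sigma+\frac{i\omega}\kappa)}\,Q\Big(\frac{|\mathbf x|}{\sqrt{2\kappa(T-t)}}\Big),\qquad \kappa,\omega>0,$$
leads to
$$(1-i\epsilon)\Big(Q_{rr}+\frac{d-1}rQ_r\Big)+i\kappa\Big(rQ_r+\frac Q\sigma\Big)-\omega Q+|Q|^{2\sigma}Q=0. \tag{2}$$
The scaling $(Q,\kappa,\omega)\mapsto(k^{1/\sigma}Q(k\,\cdot),k^2\kappa,k^2\omega)$ allows the normalisation $\omega=1$.

A *monotone profile* is an even, real-analytic, nowhere vanishing solution of (2) such that $|Q|_r<0$ for $r>0$ and
$$\frac{rQ_r}{Q}=-\frac1\sigma-\frac{i\omega}\kappa+O(r^{-2})\qquad(r\to\infty). \tag{3}$$
Then $Q\sim q_0r^{-1/\sigma-i\omega/\kappa}$ with $q_0\ne0$, and there is no rapidly oscillating tail. In particular $Q\in L^p(0,\infty)$ for $p>\sigma$, and $\Psi$ has finite energy if $s<1$.

### Known results

Numerical work of Budd, Chen and Russell [5] and of Plecháč and Šverák [13] indicates countably many NLS profiles, which continue to $\epsilon>0$.

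Proofs by hand exist for $0<s\ll1$. They are due to Kopell and Landman [9], Rottschäfer and Kaper [14], and Bahri, Martel and Raphaël [3].

All other existence proofs known to me are computer-assisted. Donninger and Schörkhuber [8] found one profile for $(d,\sigma)=(3,1)$, and Donninger and Lichtnecker [7] extended it to nearby $\sigma$. Dahne and Figueras [6] found eight profiles for $(d,\sigma)=(1,2.3)$ and two for $(3,1)$. The modulus of their $j$-th profile has $j$ intervals of monotonicity. They also obtained eight and four CGL branches, respectively. They conjecture that there are infinitely many profiles whenever $0<s<1$ [6, Conjecture 1.1].

### New results

**Theorem 1.** *Let $d\ge1$, $0<s\le1$, $\epsilon=0$ and $\omega=1$. There is a sequence $\kappa_j\to0$ for which (2) has a monotone profile $Q_j$.*

**Theorem 2.** *The sequence can be chosen so that each $Q_j$ extends to a branch. More precisely, there are $\epsilon_j>0$ and continuous functions $\kappa_j(\epsilon),\mu_j(\epsilon)>0$ on $[0,\epsilon_j)$ such that (2), with $\omega=1$ and $\kappa=\kappa_j(\epsilon)$, has a monotone profile with $Q(0)=\mu_j(\epsilon)$. At $\epsilon=0$ this profile is $Q_j$.*

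Both cases of [6] are covered. So we recover the existence of eight and two solutions in the stated function spaces, and the existence of a monotone solution, in particular for the three-dimensional cubic NLS. We also recover the existence of eight and four CGL branches, with a constant number of monotone intervals along each. Theorem 1 further proves the conjectured existence of infinitely many profiles in the whole range.

**Where this falls short of [6].** All our profiles are monotone. We do not reprove the clauses of [6, Theorems 1.2, 1.3, 1.5] that concern profiles with exactly $j\ge2$ intervals of monotonicity. Nor do we obtain numerical enclosures, local uniqueness, or the extent of the branches. Our profiles have small $\kappa$, and we do not identify them with those tabulated in [6].

### The idea

Let $\lambda=1/\kappa$ be large. We complexify the equations for the modulus and phase of $Q$. Off the real axis the fast oscillation becomes exponential growth or decay, so a contraction gives bounded solutions.

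We do this along two lines through the origin, one near the real axis and one near the imaginary axis. Call the resulting initial values $\phi(\lambda)$ and $\psi(\lambda)$. Three facts hold:

- If $\lambda$ and $\phi(\lambda)$ are real, we obtain a monotone profile.
- $\psi(\lambda)$ is real for real $\lambda$.
- $\phi-\psi$ is holomorphic and exponentially small in a whole quadrant.

The last two facts force $\operatorname{Im}\phi$ to have arbitrarily large real zeros.

The amplitude–phase variables are Madelung's, and their use for collapse goes back to Zakharov and Kuznetsov [15]. Exponentially small tails for this problem appear, non-rigorously, in Ovchinnikov and Vereshchagin [12]. For other equations, oscillation of an exponentially small term was predicted in [2] and proved in [4] by analysing complex singularities. We avoid that analysis by a variant of Landau's oscillation theorem [10]. We also use the complex scaling argument of Aguilar and Combes [1], and iterated Cauchy estimates in the manner of Neishtadt [11].

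The constants $c,C>0$ below do not depend on $\kappa$.

## 2. An oscillation lemma

**Lemma 1.** *Let $G$ be holomorphic near the quadrant $\{\operatorname{Re}\lambda\ge\Lambda,\ \operatorname{Im}\lambda\ge0\}$, with $|G|\le Ce^{-c|\lambda|}$ there. Then on $[\Lambda,\infty)$ either $\operatorname{Im}G\equiv0$, or $\operatorname{Im}G$ takes both signs on every half-line.*

*Proof.* Suppose $\operatorname{Im}G$ has one sign on a half-line. After a translation, and a change of sign if necessary, $\operatorname{Im}G\ge0$ on $[0,\infty)$.

For $0<\gamma<1$ put $M=c/(2\cos\frac{\pi\gamma}2)$. The function $Ge^{M\lambda^\gamma}$ decays exponentially in the quadrant, so we can rotate the path of integration:
$$e^M\int_1^\infty\operatorname{Im}G\,d\lambda\le\operatorname{Im}\int_0^\infty Ge^{M\lambda^\gamma}d\lambda\le\int_0^\infty|G(i\tau)|e^{c\tau^\gamma/2}d\tau.$$
The right side is bounded independently of $\gamma$, while $M\to\infty$ as $\gamma\to1$. Hence $\operatorname{Im}G=0$ on $[1,\infty)$, and everywhere by analyticity. ∎

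## 3. A change of variables

Let $\epsilon=0$ until Section 7. Put $x=\kappa r$, let a dot denote $x\,\partial_x$, and write
$$N=|Q|^{2\sigma},\qquad \frac{Q_r}{Q}=x\big(-\kappa h+i(v-\tfrac12)\big),\qquad H=x^2h. \tag{4}$$
The definition of $N$ and the imaginary and real parts of (2) give
$$\dot N=-2\sigma HN,\qquad \dot v=V:=s-(d-2H)v, \tag{5}$$
$$\omega=N+x^2(\tfrac14-v^2)-\kappa^2\big(\dot h+(d-H)h\big). \tag{6}$$
We normalise $N(0)=1/(2\sigma)$ and regard $\omega$ as a constant of integration. Set
$$W=2\sigma N+4x^2v^2,\qquad g=\tfrac12-2sv+2(d-1)v^2.$$
The derivative of (6) is
$$Wh-g+\kappa^2x^{-2}\big(\ddot h+(d-2H)\dot h-2Hh\big)=0. \tag{7}$$

Now introduce
$$z=\int_0^x\sqrt W\,dx,\qquad u=Wh-g,\qquad y=\frac{x^2}W,\qquad m=\frac z{x\sqrt W}.$$
A prime denotes $\partial_z$, so a dot is $(z/m)\partial_z$. The quantities $H=(g+u)y$, $V$ and
$$L:=\dot W/W=-2\sigma H(1-4yv^2)+8yv(v+V)$$
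are polynomials in $(y,v,u)$. The *slow variables* $X=(y,v,m)$ satisfy
$$zX'=F(X,u):=m\,\big((2-L)y,\ V,\ 1-m(1+\tfrac L2)\big),\qquad X(0)=P,\quad y\sim z^2, \tag{8}$$
where $P=(0,s/d,1)$.

To rewrite (7), let $R=g_vV-L(g+u)$, where subscripts denote partial derivatives of polynomials. Then
$$W\dot h=\dot u+R,\qquad W\ddot h=\ddot u+\dot R-L(\dot u+R),\qquad \ddot u=\frac{z^2}{m^2}u''+\frac zm\Big(1+\frac L2\Big)u'.$$
With $\Delta_{d+2}=\partial_z^2+\frac{d+1}z\partial_z$, equation (7) becomes
$$u+\kappa^2\Delta_{d+2}u=\kappa^2(Au'+B),\qquad A=\frac{d+1-m(d+1+a)}z,\quad B=-\frac{m^2b}{z^2}. \tag{9}$$
Here
$$a=R_u-\tfrac L2-2H,\qquad b=(2-L)yR_y+VR_v+(d-2H-L)R-2H(g+u).$$
We need only that $a$ and $b$ are polynomials in the ideal generated by $y$ and $V$. In particular they vanish at $X=P$, for every $u$.

The computation is reversible, also for complex $z$ and $\kappa$. Given an even holomorphic solution of (8) and (9), define
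$$x=z\exp\int_0^z(m-1)\frac{d\zeta}\zeta,\qquad W=\exp\int_0^zmL\frac{d\zeta}\zeta,\qquad N=\frac{W-4x^2v^2}{2\sigma},\qquad h=\frac{g+u}W. \tag{10}$$
Comparing logarithmic derivatives gives $y=x^2/W$ and $m=z/(x\sqrt W)$. Equation (8) then gives (5). Equation (9) gives (7), and hence (6) with $\omega=\frac1{2\sigma}-\kappa^2d\,h(0)$.

## 4. The slow variables

Let $\Omega$ be the union of the disc $|z|<r_0$ and the four open sectors of half-angle $4\delta$ about the real and imaginary half-axes. A *star domain* is an open set $U\subset\Omega$ that contains the segment $[-z,z]$ whenever it contains $z$.

**Lemma 2.** *There are small $r_0,\delta,\rho>0$ with the following property. If $u$ is even and holomorphic on a star domain $U$, with $|u|<4\rho$, then (8) has a unique even holomorphic solution on $U$. It depends holomorphically on $u$. With constants independent of $U$ and $u$:*

*(a) $|X-P|\le C\min(1,|z|^2)$ and $\operatorname{Re}m\ge c$.*

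*(b) In the sectors about the real axis, $\operatorname{Re}v\ge c$ and $\operatorname{Re}(g+u)\ge c$. There also $\operatorname{Re}(mH)\ge c$ for $|z|\ge r_0$.*

*Proof.* **Step 1: near the origin.** With $X=P+z^2\xi$, equation (8) reads
$$z\xi_1'=z^2\mathcal E_1,\qquad z\xi_2'+(d+2)\xi_2=p_2(u)\xi_1+z^2\mathcal E_2,\qquad z\xi_3'+3\xi_3=p_3(u)\xi_1+z^2\mathcal E_3.$$
The $p_i$ are polynomials in $u$, and the $\mathcal E_i$ are polynomials in $(z^2,\xi,u)$.

Substitute $\xi_1=1+\int_0^z\zeta\mathcal E_1\,d\zeta$ into the other two equations, and use $(z\partial_z+k)^{-1}\chi=\int_0^1\tau^{k-1}\chi(\tau z)\,d\tau$. For $|u|\le1$ and $r_0$ small, this gives a contraction on $U\cap\{|z|\le r_0\}$. The solution differs from the one for $u=0$ by $O(\sup|u|)$.

**Step 2: the two axes when $u=0$.** Here (5) and (6) hold with $\kappa=0$, and $X$ and $w=x^2$ are real. Put
$$d_1=d+\tfrac2\sigma,\qquad v_0=\tfrac sd,\qquad v_1=\tfrac s{d_1},\qquad D(v)=(2\sigma+4)v^2-\tfrac\sigma2.$$
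Thus $0<v_1<v_0<\frac12$. From (6) and $Wh=g$ we get
$$W=1+wD(v),\qquad W\dot v=(s-vd)+2\sigma w(\tfrac14-v^2)(vd_1-s). \tag{11}$$
In particular $v=v_0+kw+O(w^2)$ with $k>0$.

*Real axis, $w>0$.* The right side of the second equation in (11) is positive at $v_0$ and negative at $\frac12$. So $v_0<v<\frac12$. By (5), $N>0$. Hence $W\ge4wv_0^2$, and the solution exists for all $w>0$. Since $0<N=\frac1{2\sigma}-w(\frac14-v^2)$, we have $v\to\frac12$.

Moreover $g>0$ on $[0,\frac12]$. For $d=1$ this holds because $s<\frac12$, and for $d\ge2$ because $s^2<d-1$.

*Imaginary axis, $w<0$.* Since $s\le1$,
$$4v_0^2=\Big(\frac{s\sigma}{1+s\sigma}\Big)^2\le\Big(\frac\sigma{1+\sigma}\Big)^2<\frac\sigma{\sigma+2}.$$
Thus $D<0$ on $[v_1,v_0]$, and $W\ge1$ while $v$ lies in that interval. The right side of the second equation in (11) is negative at $v_0$ and positive at $v_1$. So the solution exists for all $w<0$, with $v_1<v<v_0$. As $w\to-\infty$,
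$$\dot v=\beta(v)(v-v_1)+O(1/w),\qquad \beta(v)=\frac{2\sigma d_1(\frac14-v^2)}{D(v)}<0.$$
Hence $v\to v_1$.

*Both limits are sinks.* In the coordinate $\eta=1/y-D(v)$, the vector field (8) with $u=0$ is $m$ times the field
$$\dot\eta=-2\eta,\qquad \dot v=\frac{\eta(s-vd)+2\sigma(\frac14-v^2)(vd_1-s)}{\eta+D(v)},\qquad \dot m=1-m(1+\tfrac L2).$$
On our two orbits $\eta=1/w\to0$ and $|z|\to\infty$. The limits of $(y,v)$ are equilibria with $y\ne0$, so $L\to2$. Therefore $m$ stays positive and tends to $\frac12$.

The linearisation of this field is triangular. Its eigenvalues are $-2,-4,-2$ at $v=\frac12$, and $-2,\beta(v_1),-2$ at $v=v_1$.

**Step 3: perturbation.** On each ray, (8) reads $\partial X/\partial\log|z|=F(X,u)$. Choose a small ellipsoid in $\mathbb C^3$ about each sink, on whose boundary $F(\cdot,0)$ points strictly inward. It remains forward invariant when $\rho$ is small.

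At $|z|=r_0$, the solution on a ray in one of the sectors is within $O(\delta+\rho)$ of the corresponding orbit of Step 2. By continuous dependence, it stays close to that orbit until both have entered the ellipsoid. This proves (a) and (b).

A solution of a holomorphic ODE that continues along every ray of $U$ is holomorphic on $U$. Each step preserves holomorphic dependence on $u$. ∎

We record two consequences. By (a), $A$ and $B$ are bounded holomorphic functions of $u$. Apply Cauchy's estimate in $u$, taking for $U$ a thin neighbourhood of $[-z,z]$. For $|u|,|\tilde u|\le2\rho$ this gives
$$|A|+|B|\le C,\qquad \big(|A[u]-A[\tilde u]|+|B[u]-B[\tilde u]|\big)(z)\le C\sup_{[0,z]}|u-\tilde u|. \tag{12}$$

Next, $W^2=z^2/(m^2y)$, $x^2=yW$ and $zN'=-2\sigma mHN$. So in the disc and in the sectors about the real axis,
$$|W|\asymp1+|z|,\qquad |x^2|\asymp\min(|z|,|z|^2),\qquad |N|\le C(1+|z|)^{-c}. \tag{13}$$
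Suppose also that (9) holds, with $|\kappa|\le1$ and $|u|+|\kappa u'|\le\rho$. Then $h$, $\omega$ and $\kappa^2\dot h=\kappa^2(zu'/m+R)/W$ are bounded there. Since $\operatorname{Re}v>0$, equation (6) gives
$$|x^2(v-\tfrac12)|\le C. \tag{14}$$

## 5. Two complex solutions

Let $\lambda=1/\kappa$ be complex with $|\lambda|>\Lambda$, where $\Lambda$ is large. Call $\alpha\in\mathbb C$ *admissible* if

- $\frac12<|\alpha|<2$,
- $\arg\alpha$ differs from $0$ or from $\frac\pi2$ by less than $3\delta$, and
- $\frac\delta2<\arg(\lambda\alpha)<\pi-\frac\delta2$.

Fix $c_0>0$ so small that all the strips $S_\alpha=\{|\operatorname{Im}(z/\alpha)|<c_0\}$ lie in $\Omega$. On even holomorphic functions on $S_\alpha$ we use the norm
$$\|u\|=\sup(|u|+|\kappa u'|).$$

**Lemma 3.** *For admissible $\alpha$, the system (8), (9) has a solution on $S_\alpha$ with $\|u\|\le C|\kappa|$. Its value $h(0)$ is holomorphic in $\lambda$ and locally independent of $\alpha$. This value is real if $\lambda>0$ and $\alpha=i$.*

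*Proof.* Put $z=\alpha\tau$ and $\nu=-i\lambda\alpha$, so that $|\arg\nu|<\frac\pi2-\frac\delta2$. In the variable $\tau$, the operator on the left of (9) is the radial part of $1-\nu^{-2}\Delta$ on $\mathbb R^{d+2}$.

Its fundamental solution is the Bessel kernel $\Gamma_\nu(p)=\nu^{d+2}\Gamma(\nu|p|)$, where $\Gamma(\varrho)=(2\pi)^{-1-d/2}\varrho^{-d/2}K_{d/2}(\varrho)$. This kernel decays exponentially. By scaling, $\|\Gamma_\nu\|_{L^1}\le C$ and $\|\nabla\Gamma_\nu\|_{L^1}\le C|\nu|$.

For $\chi$ even, bounded and holomorphic on $S_\alpha$, set
$$\mathcal K\chi(\alpha\tau)=\int_{\mathbb R^{d+2}}\Gamma_\nu(p)\,\chi\Big(\alpha\sqrt{(\tau-p_1)^2+p_2^2+\dots+p_{d+2}^2}\Big)\,dp.$$
The argument of $\chi$ lies in $S_\alpha$, because for $Y\in\mathbb C^{d+2}$
$$2\big(\operatorname{Im}\sqrt{Y\cdot Y}\big)^2=|Y\cdot Y|-\operatorname{Re}(Y\cdot Y)\le2|\operatorname{Im}Y|^2.$$
So $\mathcal K\chi$ is even and holomorphic. Putting the derivative on the kernel gives $\|\mathcal K\chi\|\le C\sup|\chi|$. The identity $(1+\kappa^2\Delta_{d+2})\mathcal K\chi=\chi$ holds for real $\tau$, hence on the whole strip.

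By (12), the map $u\mapsto\kappa^2\mathcal K(Au'+B)$ has size $O(\kappa)$ and Lipschitz constant $O(\kappa)$ on the ball $\|u\|\le\rho$. Its unique fixed point is our solution.

In the variable $\tau$, the parameter $\alpha$ enters (8) only through the condition $y\sim\alpha^2\tau^2$. So the Picard iterates, and hence $h(0)=g(v_0)+u(0)$, are holomorphic in $(\lambda,\alpha)$.

Decreasing $|\alpha|$ only restricts the fixed-point equation, in the variable $z$, to a narrower strip. Thus $h(0)$ does not depend on $|\alpha|$. Being holomorphic, it is locally constant in $\alpha$.

Finally, if $\lambda>0$ and $\alpha=i$, then $\nu$ and $\alpha^2$ are real. All the iterates are then real for real $\tau$. ∎

Define
$$\phi(\lambda)=h(0)\ \text{ for }\alpha=e^{2i\delta},\qquad \psi(\lambda)=h(0)\ \text{ for }\alpha=ie^{-2i\delta}.$$
Both choices are admissible for $-\delta<\arg\lambda<\frac\pi2+\delta$. For $\lambda>0$ we can rotate the second one to $\alpha=i$. Hence **$\psi$ is real on the real axis.**

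**Lemma 4.** $|\phi(\lambda)-\psi(\lambda)|\le Ce^{-c|\lambda|}$.

*Proof.* Both solutions $u$ are defined for $|z|<c_0$. Let $\chi$ be their difference, and let $M(\varrho)=\sup_{|z|<\varrho}|\chi|$. Fix $k\ge1$. On $|z|<\varrho-k|\kappa|$, Cauchy's estimate and $\chi'(0)=0$ give
$$|\chi'|\le\frac{M(\varrho)}{k|\kappa|},\qquad |\chi''|,\ \Big|\frac{\chi'}z\Big|\le\frac{2M(\varrho)}{k^2|\kappa|^2}.$$
Subtract the two equations (9) and use (12). If $k$ and $\Lambda$ are large, we obtain
$$M(\varrho-k|\kappa|)\le C(k^{-2}+|\kappa|)M(\varrho)\le\tfrac12M(\varrho). \tag{15}$$
Iterating gives $M(c_0/2)\le Ce^{-c|\lambda|}$. Since $\phi-\psi=\chi(0)$, the lemma follows. ∎

## 6. Proof of Theorem 1

**Lemma 5.** *If $\lambda>\Lambda$ and $\phi(\lambda)$ is real, then (2) has a monotone profile with $\kappa=1/\lambda$ and $\omega=\frac1{2\sigma}+O(\kappa^2)$.*

*Proof.* Take the solution on $S_\alpha$ with $\alpha=e^{2i\delta}$. Equations (5) and (6) determine the Taylor coefficients of $N,v,h$ in $x$ recursively from $N(0)$ and $h(0)$. So these coefficients are real, and $u(\bar z)=\overline{u(z)}$ near $0$. By reflection the solution extends to $S_\alpha\cup S_{\bar\alpha}$, with $|u|+\kappa|u'|\le C\kappa$.

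*Filling the sector between the strips.* Let $T_\ell=\{|\arg z|\le2\delta,\ \operatorname{Re}z\le\ell\}$. Let $\ell_*$ be the supremum of those $\ell$ for which the solution extends holomorphically to a neighbourhood of $T_\ell$, with $|u|+\kappa|u'|\le\rho$ on $T_\ell$. Then $\ell_*>c_0/2$.

For $c_0/2\le\ell<\ell_*$, consider the vertical side $z=\ell+i\theta$ of $T_\ell$. On it, (9) and (12) give $\chi:=u+\kappa^2u''=O(\kappa)$. The functions $u_\pm=u\pm i\kappa u'$ satisfy
$$\kappa\,\partial_\theta u_\pm=\pm(u_\pm-\chi).$$
They are $O(\kappa)$ at both endpoints, since these lie in the strips. Integrate $u_-$ upward and $u_+$ downward. This gives $|u|+\kappa|u'|\le C\kappa\le\rho/2$ on the whole side, uniformly in $\ell$.

By Lemma 2, $X$ is bounded as well. If $\ell_*$ were finite, local existence for the ODE would continue the solution past $\ell_*$ with the required bound. Hence $\ell_*=\infty$.

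*The profile.* For $z>0$ everything is real, and $x$ increases from $0$ to $\infty$. We have $N>0$, and $h>0$ by Lemma 2(b). Define $Q$ by (4) with $Q(0)=N(0)^{1/(2\sigma)}$. It solves (2), and $|Q|_r<0$ for $r>0$.

It remains to prove (3), with $\kappa$ now fixed. By (14), the function $q=rQ_r/Q=-H+i\lambda x^2(v-\frac12)$ is bounded and holomorphic in the sector. By Cauchy's estimate, $\dot q$ is bounded on the real axis. Equation (2) reads
$$(1-i\epsilon)r^{-2}\big(\dot q+q^2+(d-2)q\big)+i\kappa(q+\tfrac1\sigma)-\omega+N=0.$$
Hence $q=-\frac1\sigma-\frac{i\omega}\kappa+O(r^{-2}+N)$. By (13), $N=O(r^{-c})$. Then $\dot N=2\sigma(\operatorname{Re}q)N=(-2+O(r^{-c}))N$, so $N=O(r^{-2})$. This proves (3). ∎

Now apply Lemma 1 to $G=\phi-\psi$, as Lemma 4 allows. On the real axis $\operatorname{Im}G=\operatorname{Im}\phi$. In either alternative of Lemma 1, $\operatorname{Im}\phi$ has zeros $\lambda_j\to\infty$. Each zero gives a monotone profile by Lemma 5. After rescaling to $\omega=1$, its parameter is $\kappa_j\sim2\sigma/\lambda_j\to0$. Theorem 1 is proved. ∎

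## 7. Proof of Theorem 2

Multiply (2) by $1+i\epsilon$ and use $r/\sqrt{1+\epsilon^2}$ as the new radial variable. The equation becomes
$$Q_{rr}+\tfrac{d-1}rQ_r+(1+i\epsilon)\big(i\kappa(rQ_r+Q/\sigma)-\omega Q+NQ\big)=0.$$
The substitution (4) gives (5) and (6) with two changes. The right side of (6) gains the term $\epsilon\kappa(H-\frac1\sigma)$. Also, $V$ is replaced by $V+f$, where
$$f=-\epsilon\lambda E,\qquad E=N-\omega-x^2(v-\tfrac12). \tag{16}$$

Make the same replacement in $L,R,F,a,b$, and keep $g$ unchanged. Then (8) holds with $P=(0,(s+f(0))/d,1)$, and (9) becomes
$$u+\kappa^2\Delta_{d+2}u=\kappa^2(Au'+B)+J, \tag{17}$$
where
$$J=-2vf-\kappa^2mR_f\frac{f'}z+\frac{\epsilon\kappa}W\Big(\frac zmu'+R+2(g+u)\Big).$$

### Step 1: solutions near the real axis

Let $\alpha=e^{2i\delta}$, and let $\epsilon$ be complex with $|\epsilon|<|\kappa|^3$. First regard $f$ as a given even holomorphic function on $S_\alpha$, with $\sup(|f|+|f'|)<2|\kappa|$.

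By Schwarz's lemma, $f'/z$ and $(f-f(0))/z^2$ are $O(\kappa)$. Lemma 2 therefore still holds. In its Step 1, the equation for $\xi_2$ gains the bounded term $(f-f(0))/z^2$, and the coefficients now depend on $f$. In its Step 3, $f$ is one more small perturbation.

By (13), $J=O(\kappa)$ for $\|u\|<4\rho$. So, by Cauchy's estimate, its Lipschitz constant on $\|u\|\le\rho$ is $O(\kappa)$. The contraction of Lemma 3 thus solves (17), with $\|u\|\le C|\kappa|$ and holomorphic dependence on $f$.

The modified equation (6) then holds with a constant $\omega$, and (14) follows as before. Together with (13), this gives
$$E=O(1),\qquad E'=-\frac mz\big(2\sigma HN+x^2(2v-1+V+f)\big)=O(1). \tag{18}$$
Hence the holomorphic map $f\mapsto-\epsilon\lambda E$ sends the ball of radius $2|\kappa|$ into a ball of radius $C|\kappa|^2$. It is therefore a contraction on the ball of radius $|\kappa|$.

Its fixed point solves the full system. The value $h(0)$ is a holomorphic function
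$$\phi(\lambda,\epsilon)=\sum_{n\ge0}\phi_n(\lambda)\epsilon^n,$$
and $\phi_0$ is the function $\phi$ of Section 5.

### Step 2: real values give profiles

Suppose $\lambda$, $\epsilon$ and $\phi(\lambda,\epsilon)$ are real. Repeat the proof of Lemma 5, adding the condition $|f|+|f'|\le\kappa$ to the definition of $\ell_*$.

The Taylor recursion is still real. We still have $u+\kappa^2u''=O(\kappa)$ on the vertical sides, because $J=O(\kappa)$. By (16) and (18), the added condition improves to $|f|+|f'|\le C\kappa^2$. The rest of the proof is unchanged and gives a monotone profile.

### Step 3: the Taylor coefficients in $\epsilon$

We have not excluded $\operatorname{Im}\phi_0\equiv0$, so we need the alternative of Lemma 1 for every coefficient.

**Lemma 6.** *For each $n$, the function $\operatorname{Im}\phi_n$ on $(\Lambda,\infty)$ vanishes identically or takes both signs on every half-line.*

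*Proof.* We solve (8), (16) and (17) as formal power series in $\epsilon$ on every admissible strip. Order zero is given by Lemma 3. Constants, and the lower bound on $|\lambda|$, may now depend on $n$.

Call a function *tempered* if it is $O(|\lambda|^k(1+|z|)^k)$ for some $k$. Suppose the coefficients of $X,u,u',f,f'$ of order less than $n$ are tempered. By (10) and Lemma 2(a), so are those of $1/m$, $W^{\pm1}$, $x^2$, $N$ and $\omega$. Hence $f_n=-\lambda E_{n-1}$ and its derivative are known and tempered.

At order $n$, equation (8) is linear:
$$zX_n'=F_XX_n+F_uu_n+(\text{a known tempered term}).$$
The initial conditions are $X_n(0)=(0,f_n(0)/d,0)$ and $y_n=O(z^4)$. Solve this near $0$ as in Step 1 of Lemma 2, and then along rays. Since $F_X$ is bounded, Gronwall's inequality shows that the part of $X_n$ independent of $u_n$ is tempered.

Equation (17) at order $n$ therefore takes the form
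$$u_n=\mathcal K(\mathcal Lu_n+J_n^*).$$
Here $J_n^*$ is known and tempered, and $\mathcal L$ is the derivative of $u\mapsto\kappa^2(Au'+B)$ at the solution of order zero. By (12),
$$|\mathcal L\chi(z)|\le C|\kappa|\sup_{[0,z]}(|\chi|+|\kappa\chi'|).$$
Because $\Gamma_\nu$ decays exponentially, the bound for $\mathcal K$ also holds with the weight $(1+|z|)^{-k}$ in both norms. For large $|\lambda|$, a Neumann series gives a unique $u_n$ in this weighted space. This completes the induction.

For $\alpha=e^{2i\delta}$, uniqueness shows that we have constructed the Taylor coefficients of the solution in Step 1. Let $\psi_n$ be the $n$-th coefficient of $h(0)$ for $\alpha=ie^{-2i\delta}$. The construction is holomorphic in $(\lambda,\alpha)$, independent of $|\alpha|$, and real for $\lambda>0$ and $\alpha=i$. As in Lemma 3, $\psi_n$ is therefore real on the real axis.

Finally, compare the two formal solutions near $0$. Suppose their coefficients of order less than $n$ differ by $O(e^{-c|\lambda|})$ on some disc. For $n=1$ this was shown in Lemma 4. Subtract the two equations of order $n$. The argument for (15) shows that the difference of the two functions $u_n$ satisfies
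$$M(\varrho-k|\kappa|)\le\tfrac12M(\varrho)+Ce^{-c|\lambda|},$$
with a smaller $c$. Initially $M$ is bounded by a power of $|\lambda|$. So iteration makes the difference exponentially small on a smaller disc.

By induction, $|\phi_n-\psi_n|\le Ce^{-c|\lambda|}$. Now apply Lemma 1. ∎

### Step 4: the branches

If every $\operatorname{Im}\phi_n$ vanishes identically, then $\phi(\lambda,\epsilon)$ is real for all real arguments. In that case each fixed $\lambda>\Lambda$ gives a branch.

Otherwise, let $n$ be the first index with $\operatorname{Im}\phi_n\not\equiv0$. The function $\Phi=\epsilon^{-n}\operatorname{Im}\phi(\lambda,\epsilon)$ is real-analytic, including at $\epsilon=0$. By Lemma 6, $\Phi(\cdot,0)$ has zeros $\lambda_j\to\infty$ of odd order.

Near $(\lambda_j,0)$, the Weierstrass preparation theorem identifies the zeros of $\Phi$ with the roots of a real polynomial in $\lambda$ of odd degree. These roots are convergent Puiseux series in $\epsilon$. The non-real series come in conjugate pairs, so one root $\lambda_j(\epsilon)$ is real for all small $\epsilon\ge0$.

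By Step 2, every point of this curve gives a monotone profile. Its frequency $\omega=\frac1{2\sigma}+O(\kappa^2)$ depends continuously on $\epsilon$. Rescaling to $\omega=1$ gives the continuous functions
$$\kappa_j(\epsilon)=\frac1{\omega\lambda_j(\epsilon)},\qquad \mu_j(\epsilon)=(2\sigma\omega)^{-1/(2\sigma)}.$$
Theorem 2 is proved. ∎
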